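# Sharp relaxation and mixing times for a polymer in the depinned phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat-bath dynamics of a lattice path of length 2L that is repelled by a penetrable line. Its relaxation and mixing times were known to lie between $cL^{5/2}(\log L)^{-8}$ and $L^{9/2+o(1)}$, and the order $L^{5/2}$ had been conjectured. We prove that both are asymptotic to a universal constant times $\frac{1-\lambda}{\lambda}L^{5/2}\log L$, where $\lambda<1$ is the weight of a contact. We also determine the worst-case total variation profile.

## 1. Introduction

Let $N=2L$ and fix $\lambda\in(0,1)$. Consider paths $\eta=(\eta_0,\dots,\eta_N)$ with steps $\pm1$ and $\eta_0=\eta_N=0$. Let $\mu=\mu_N$ be the probability measure proportional to $\lambda^{\#\{0<x<N:\,\eta_x=0\}}$. In the heat-bath dynamics, each $\eta_x$ is resampled at rate one from its conditional law given the other heights.

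Let $P_t$ be the semigroup, and let $\gamma_1\le\gamma_2$ be the two smallest nonzero eigenvalues of minus the generator. Put
$$T_{\rm rel}=1/\gamma_1,\qquad T_{\rm mix}(\delta)=\inf\{t:\max_\eta\|P_t(\eta,\cdot)-\mu\|_{TV}\le\delta\},\qquad T_{\rm mix}=T_{\rm mix}(1/(2e)).$$

**Previous results.** To our knowledge, the best bounds were
$$c\,L^{5/2}(\log L)^{-8}\le T_{\rm rel}\le T_{\rm mix}\le L^{9/2+o(1)}.$$
The lower bound is due to Caputo, Martinelli and Toninelli [1, Theorem 3.5]. The upper bound is the main theorem of Caputo, Lacoin, Martinelli, Simenhaus and Toninelli [2, Theorem 1.1]. Both papers suggest that the true order is $L^{5/2}$.

Metastability on the time scale $T_{\rm rel}$ is studied in [2] and by Beltrán and Landim [3]. In particular, [2, Theorem 1.5] gives the total variation profile started from the maximal path. Landim's survey [4, §15.5] records the asymptotics of the gap as unknown.

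**New results.**

**Theorem 1.** There is a constant $\kappa\in(0,\infty)$ such that, for every $\lambda\in(0,1)$,
$$T_{\rm mix}\sim T_{\rm rel}\sim\frac{3\pi^{3/2}}{64}\,\kappa\,\frac{1-\lambda}{\lambda}\,L^{5/2}\log L\qquad(L\to\infty).$$

So the conjectured exponent is correct, but the conjectured order misses a logarithm. The constant $\kappa$ is defined in (7) by a variational problem for uniform Dyck paths. We do not evaluate it in closed form.

Let $S(\eta)\in\{\pm1\}$ be the sign of the longest excursion of $\eta$, taking the leftmost in case of a tie.

**Theorem 2.** There are numbers $b_\eta\in[-1,1]$ such that
$$\max_\eta\ \sup_{t\ge L^{12/5}(\log L)^5}\big\|P_t(\eta,\cdot)-(1+b_\eta e^{-t/T_{\rm rel}}S)\mu\big\|_{TV}\to0 .$$
Moreover, $T_{\rm mix}(\delta)\sim T_{\rm rel}\log\frac1{2\delta}$ for every $\delta\in(0,1/2)$.

**Method.** In the heuristic of [1, 2], the path changes phase by moving one crossing across the system. We show that moving the crossing by one step has resistance of order $\log L$, because each dyadic scale of the two adjacent excursions contributes equally.

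We use Wilson's coupling argument [5], adapted to a wall as in [1], and a martingale decomposition in the style of Lu and Yau. We also use the canonical paths of Jerrum and Sinclair, and the corrector idea from homogenization.

**Notation.** Let $\eta^x$ be $\eta$ with its corner at $x$ flipped, and set $\eta^x=\eta$ if there is no corner. Put $\nabla_xf(\eta)=f(\eta^x)-f(\eta)$ and $|\nabla f|^2=\sum_x(\nabla_xf)^2$. The Dirichlet form is a sum over *edges*, that is, unordered pairs of paths differing by one flip:
$$\mathcal E(f)=\sum_{\{\eta,\eta'\}}\frac{\mu(\eta)\mu(\eta')}{\mu(\eta)+\mu(\eta')}(f(\eta)-f(\eta'))^2\le\tfrac14\mu(|\nabla f|^2).\tag{1}$$
Paths are interpolated linearly and extended by zero, and $\zeta^{(r)}(y)=r^{-1/2}\zeta(ry)$. Constants $c,C$ may change from line to line. They never depend on the length of the path.

## 2. Paths above a wall

### 2.1 Coupling estimates

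A *wall chain* is the heat-bath chain for the uniform measure $\nu$ on nonnegative paths $(\zeta_0,\dots,\zeta_n)$ with prescribed endpoints. Write $\mathcal A$ for its generator and $Q_t$ for its semigroup. Its Dirichlet form is
$$\mathcal D=\sum_x\mathcal D_x,\qquad \mathcal D_x(f)=\tfrac14\nu\big((\nabla_xf)^2;\,\zeta^x\ge0\big).$$
Let $\|\nabla_xf\|_\infty$ be the maximum of $|\nabla_x f|$ over allowed flips. With $\Delta u_x=\frac12(u_{x-1}+u_{x+1})-u_x$,
$$\mathcal A\zeta_x=\Delta\zeta_x+\mathbf 1\{\zeta_{x-1}=\zeta_{x+1}=0\}.\tag{2}$$

Running two copies with the same clocks and the same uniform variables preserves their order. The indicator in (2) is decreasing in $\zeta$. So for ordered copies $\zeta\le\zeta'$, possibly with different endpoints, $m_x(t)=\mathbb E[\zeta'_x(t)-\zeta_x(t)]$ satisfies
$$\partial_tm_x\le\Delta m_x\qquad(0<x<n).\tag{3}$$
Let $p_t(x,y)$ be the kernel of the rate-one simple random walk killed at $0$.

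**Lemma 3.** For every wall chain:

(a) $\operatorname{Var}_\nu f\le8\sum_xx^2\mathcal D_x(f)$.

(b) $\|\nabla_xQ_tf\|_\infty\le\sum_yp_t(x,y)\|\nabla_yf\|_\infty$.

*Proof.* (a) Update site $x$ at rate $x^2$ instead, so that $\partial_tm_x\le x^2\Delta m_x$. Since $\Delta\sqrt x\le-\frac18x^{-3/2}$ and $m_0=m_n=0$, summation by parts gives
$$\partial_t\sum_{0<x<n} x^{-3/2}m_x\le\sum_{0<x<n}\sqrt x\,\Delta m_x\le-\tfrac18\sum_{0<x<n} x^{-3/2}m_x .$$
The maximal and minimal copies therefore differ at time $t$ with probability $O_n(e^{-t/8})$. Hence this chain has gap at least $1/8$, which is (a).

(b) Two paths $\zeta,\zeta'$ can be joined, through their maximum, using $|\zeta_y-\zeta'_y|/2$ flips at each site $y$. If two copies initially differ by a flip at $x$, then (3) gives $m_y(t)\le2p_t(x,y)$. Combine these two facts. ∎

### 2.2 Dyck paths

For even $n$, let $\nu_n$ be the uniform law on Dyck paths of length $n$. The number of nonnegative paths from $0$ to $y$ in $s$ steps is
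$$B(s,y)=\frac{(y+1)\,s!}{(\frac{s-y}2)!\,(\frac{s+y}2+1)!}.$$

Let $\mathsf R$ be the walk started at $0$ that steps from $y$ to $y\pm1$ with probability $\frac12\pm\frac1{2(y+1)}$. Pitman's theorem [6] says that we may take $\mathsf R_x=2\max_{u\le x}\mathsf W_u-\mathsf W_x$, with $\mathsf W$ a simple random walk. Thus $\mathsf R^{(r)}$ converges in law to the three-dimensional Bessel process $R$.

For even $s$, the density of $\nu_n$ with respect to $\mathsf R$ on $[0,s]$ is $2^sB(n-s,\zeta_s)/((\zeta_s+1)B(n,0))$. It is largest at $\zeta_s=0$. Since $4B(n-2,0)/B(n,0)=\frac{n+2}{n-1}$,
$$\text{the density of $\nu_n$ with respect to $\mathsf R$ on $[0,s]$ is at most }1+Cs/n\qquad(s\le n/2).\tag{4}$$
Pitman's representation and reversal of the path now give
$$\|\zeta_x-\zeta_y\|_{L^p(\nu_n)}\le C_p|x-y|^{1/2},\qquad\|\max\zeta\|_{L^p(\nu_n)}\le C_p\sqrt n.\tag{5}$$
The first bound extends to concatenations of uniform Dyck paths or excursions of prescribed lengths. Indeed, two points in different pieces are separated by a deterministic zero.

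Let $\nu_n^0=\nu_n(\cdot\mid\zeta_2=0)$ and $h=1-d\nu_n^0/d\nu_n$. The formula for $B$ gives, for $2\le s\le n$,
$$h_s:=\nu_n(h\mid\zeta_x,\,x\ge s)=1-c_s\big[(s+1)^2-(\zeta_s+1)^2\big],\qquad c_s=\frac{n-1}{(n+2)s(s-1)}.\tag{6}$$
As $h_s$ is centred, (5) yields $\|h_s\|_2\le C/s$.

With $\langle\cdot,\cdot\rangle$ the inner product of $L^2(\nu_n)$, define
$$\mathcal J_n(f)=2\langle h,f\rangle-\mathcal D(f),\qquad K_n=\sup_f\mathcal J_n(f),\qquad\kappa=\limsup_{n\to\infty}\frac{K_n}{\log n}.\tag{7}$$
Thus $K_n$ is the best constant in $(\nu_nf-\nu_n^0f)^2\le K_n\mathcal D(f)$.

**Lemma 4.** $0<\kappa<\infty$.

*Proof.* Let $E_k$ be conditional expectation given $(\zeta_x:x\ge 2^k\wedge n)$. For $k\ge1$ with $2^k<n$, put
$$d_k=E_kh-E_{k+1}h=(1-E_{k+1})\,c_{2^k}(\zeta_{2^k}+1)^2 .$$
Then $h=\sum_kd_k$ and $\|d_k\|_2\le C2^{-k}$.

If $E_{k+1}e=0$, then Lemma 3(a), applied conditionally, gives
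$$|\langle e,f\rangle|\le\|e\|_2\Big(8\sum_{x<2^{k+1}}x^2\mathcal D_x(f)\Big)^{1/2}.\tag{8}$$
Also $x^2\sum_{k:2^{k+1}>x}4^{-k}\le C$. So if $E_{k+1}e_k=0$ and $\|e_k\|_2\le a2^{-k}$ for every $k$, Cauchy–Schwarz gives
$$\Big\langle\sum_ke_k,f\Big\rangle^2\le Ca^2\log n\;\mathcal D(f).\tag{9}$$
Taking $e_k=d_k$ proves $K_n\le C\log n$.

For the lower bound, take $f=\sum_{n^{1/4}\le x\le n^{1/2}}(\zeta_x+1)^2/x$. By (5), $\mathcal D(f)\le C\log n$. In this range $\operatorname{Var}((\zeta_x+1)^2)\ge cx^2$, by (4) and convergence to $R$. Hence (6) gives $\langle h,f\rangle\ge c\log n$, and so $K_n\ge c\log n$. ∎

## 3. The lower bound on the gap

### 3.1 Skeletons

A *word* is a finite sequence of pairs $(n_i,\mathsf s_i)$, with $n_i\ge2$ even and $\mathsf s_i=\pm$. Its length is $\sum n_i$. The *skeleton* $\sigma$ of $\eta$ is the word listing the lengths and signs of its excursions. Let $\mathcal N$ be the number of excursions.

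Under $\mu_\sigma=\mu(\cdot\mid\sigma)$ the excursions are independent. An excursion of length $n$, taken in absolute value and without its first and last steps, is a Dyck path of law $\nu_{n-2}$ raised by one.

Let $q(n)\sim\sqrt{2/\pi}\,n^{-3/2}$ be the law of the first return of simple random walk. It is decreasing on the even integers. Give each word the weight $w=\prod_i(\lambda q(n_i)/2)$. All words, including the empty one, have total weight $1/(1-\lambda)$. We have $\mu(\sigma)=w(\sigma)/Z_N$, where
$$Z_N=\sum_k\lambda^kq^{*k}(N)\sim\frac{\lambda}{(1-\lambda)^2}\,q(N).$$
This follows from the standard facts $q^{*k}(n)\sim kq(n)$ and $q^{*k}(n)\le Ck^{5/2}q(n)$; see [7]. These also give $\mu(\mathcal N)\le C$.

A *decoration* $\mathbf d=(\mathsf s,u,v,u')$ consists of a sign and three possibly empty words, of total length $|\mathbf d|$. The numbers $p(\mathbf d)=\frac12(1-\lambda)^3w(u)w(v)w(u')$ sum to one. For even $a$, consider the skeleton
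$$\sigma(\mathbf d,a)=u\ (a,\mathsf s)\ v\ (N-|\mathbf d|-a,-\mathsf s)\ u'.$$
Uniformly for $|\mathbf d|\le\sqrt N$ and for $s=a/N$ in compact subsets of $(0,1)$,
$$\mu(\sigma(\mathbf d,a))\sim p(\mathbf d)\,\beta\,N^{-3/2}(s(1-s))^{-3/2},\qquad\beta=\frac{\lambda}{(1-\lambda)\sqrt{2\pi}}.\tag{10}$$

Put $I=\int_0^1(s(1-s))^{3/2}ds=3\pi/128$. The assertion of Theorem 1 about $T_{\rm rel}$ is equivalent to
$$\gamma_1\sim\frac{4\beta}{I\kappa\,N^{5/2}\log N}.\tag{11}$$

### 3.2 Transferring length between excursions

A *move* $\sigma\to\sigma'$ shortens one excursion by $2$, deleting it if its length was $2$, and lengthens another by $2$. Its *span* is the total length of the excursions strictly between these two.

Let $\mathcal E_{\sigma,i}$ be the part of $\mathcal E(f)$ coming from flips inside the $i$-th excursion that preserve the skeleton $\sigma$. Then $\sum_{\sigma,i}\mathcal E_{\sigma,i}\le\mathcal E(f)$. Put $K^*=\max_{n\le N}K_n$, so that $K^*\le(\kappa+o(1))\log N$.

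**Lemma 5.** Fix $\ell\ge0$ and $f$. One can assign numbers $\mathcal B\ge0$ to the moves of span at most $\ell$, with total sum at most $C_\ell\mathcal E(f)$, so that each such move satisfies
$$|\mu_\sigma f-\mu_{\sigma'}f|\le\sqrt{\frac{K^*\mathcal E_{\sigma,i}}{\mu(\sigma)}}+\sqrt{\frac{K^*\mathcal E_{\sigma',j}}{\mu(\sigma')}}+\sqrt{\frac{\mathcal B}{\mu(\sigma)}}.$$
Here $i$ labels the excursion of $\sigma$ to be shortened, and $j$ the lengthened excursion of $\sigma'$.

*Proof.* Read each of the two excursions from the end facing the other. Let $\mu^0_\sigma$ be $\mu_\sigma$ conditioned on excursion $i$ starting with absolute heights $0,1,2,1$. If its length is $2$, impose no condition. Define $\mu^0_{\sigma'}$ in the same way using excursion $j$. By the definition of $K_n$ and Jensen's inequality, the first two terms bound $|\mu_\sigma f-\mu^0_\sigma f|$ and $|\mu_{\sigma'}f-\mu^0_{\sigma'}f|$.

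Delete the second and third steps of excursion $i$, or both of its steps if it has length $2$. Insert the corresponding pair in excursion $j$. This is a bijection between the supports of the uniform measures $\mu_\sigma^0$ and $\mu^0_{\sigma'}$.

Corresponding paths agree outside an interval of length $\ell+4$. Join them by at most $C_\ell$ flips inside that interval. Along these flips $\mu$ changes by a bounded factor, and $\mu^0_\sigma(\eta)\le4\mu(\eta)/\mu(\sigma)$. Cauchy–Schwarz gives
$$(\mu^0_\sigma f-\mu^0_{\sigma'}f)^2\le\mathcal B/\mu(\sigma),$$
where $\mathcal B$ is $C_\ell$ times the sum of the terms of (1) over the edges used, counted with multiplicity. An edge determines the interval, the initial path and the move up to $C_\ell$ choices. This bounds the total sum. ∎

Let $\sigma_\pm$ be the two skeletons with a single excursion.

**Proposition 6.** For every even $N\ge2$ and every $f$,
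$$\mu\big[(f-\mu_{\sigma_S}f)^2\big]\le CN^2\log N\;\mathcal E(f).$$

*Proof.* Lemma 3(a) and tensorization give $\mu[\operatorname{Var}(f\mid\sigma)]\le8N^2\mathcal E(f)$. It remains to compare $\mu_\sigma f$ with $\mu_{\sigma_S}f$.

For $\sigma\ne\sigma_\pm$, define $\hat\sigma$ by lengthening the leftmost longest excursion by $2$ at the expense of its left neighbour. If it has no left neighbour, use the right one. Iterating this map reaches $\sigma_S$ in at most $N/2$ moves.

We claim that the skeletons whose orbit passes through a given $\sigma$ have total weight at most $CNw(\sigma)$. Let $n$ be the longest length in $\sigma$. Any such skeleton is obtained from $\sigma$ by lengthening at most one neighbour of the longest excursion, by some $b\ge0$, and replacing the longest excursion by a word of length $n-b$. That word contains a longest excursion of the new skeleton, so $b\le n/2$. Lengthening the neighbour does not increase its weight, and the possible words have total weight $Z_{n-b}\le Cq(n)$. Summing over $b$ and the two neighbours proves the claim.

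Cauchy–Schwarz along orbits now gives
$$\sum_\sigma\mu(\sigma)(\mu_\sigma f-\mu_{\sigma_S}f)^2\le CN^2\sum_{\sigma\ne\sigma_\pm}\mu(\sigma)(\mu_\sigma f-\mu_{\hat\sigma}f)^2 .$$
We have $\mu(\hat\sigma)\ge c\mu(\sigma)$, and each skeleton has at most six preimages. By Lemma 5 with $\ell=0$, the last sum is at most $C(K^*+1)\mathcal E(f)$. ∎

Functions of $S$ form a two-dimensional space, so the min-max principle gives
$$\gamma_2\ge c/(N^2\log N).\tag{12}$$

Let $g$ be an eigenfunction for $\gamma_1$ with $\mu(g^2)=1$. The bound of [1] quoted in the introduction gives $\gamma_1N^2\log N\to0$. Since $\mu(g)=\mu(S)=0$, Proposition 6 shows that, for a suitable choice of the sign of $g$,
$$\|g-S\|_{L^2(\mu)}\to0,\qquad\mu_{\sigma_\pm}g\to\pm1 .\tag{13}$$

### 3.3 Proof of the lower bound in (11)

Fix a finite set $\mathcal U$ of decorations and an even $a_0>\max_{\mathcal U}|\mathbf d|$. Consider the skeletons $\sigma(\mathbf d,a)$ with $\mathbf d\in\mathcal U$ and $a_0\le a\le N-|\mathbf d|-a_0$. They are all distinct. Each has probability at least $c_{\mathcal U}N^{-3/2}$, so (10) gives
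$$\Sigma_{\mathbf d}:=\sum_a\frac1{\mu(\sigma(\mathbf d,a))}\sim\frac{I\,N^{5/2}}{2\beta\,p(\mathbf d)} .$$

For fixed $\mathbf d$, the two extreme skeletons have probabilities bounded below and opposite values of $S$. By (13), the averages of $g$ on them differ by $2+o(1)$. Apply Lemma 5 with $f=g$ to the moves $a\to a+2$, and use Cauchy–Schwarz:
$$2-o(1)\le\sqrt{2K^*\Sigma_{\mathbf d}\,\mathcal E_{\mathbf d}}+\sqrt{C_{\mathcal U}\Sigma_{\mathbf d}\,\gamma_1},\qquad\mathcal E_{\mathbf d}=\sum_{a,i}\mathcal E_{\sigma(\mathbf d,a),i}.$$
Divide by $\Sigma_{\mathbf d}$ and sum over $\mathbf d$. Since $\sum_{\mathbf d}\mathcal E_{\mathbf d}\le\gamma_1$, a second use of Cauchy–Schwarz gives
$$(4-o(1))\sum_{\mathbf d\in\mathcal U}\Sigma_{\mathbf d}^{-1}\le\big(\sqrt{2K^*}+C_{\mathcal U}\big)^2\gamma_1 .$$
Hence $\liminf\gamma_1N^{5/2}\log N\ge4\beta\,p(\mathcal U)/(I\kappa)$. Let $p(\mathcal U)\uparrow1$. ∎

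## 4. Smooth near-optimizers for the problem (7)

For the matching bound we need near-optimizers that behave smoothly when the path is translated. We build them from one smooth functional, repeated on a geometric sequence of scales.

For functions on $(0,\infty)$ write $(\psi,\omega)=\int\psi\,\omega\,dy$. A *cylinder function* has the form
$$F(\omega)=\Psi\big((\psi_1,\omega),\dots,(\psi_d,\omega)\big),$$
where $\psi_l\in C_c^\infty(0,\infty)$, and $\Psi$ is smooth and bounded with all derivatives bounded. Define
$$DF(\omega)(y)=\sum_l\partial_l\Psi\;\psi_l(y),\qquad\mathsf TF(\omega)=\frac{d}{da}F(\omega(a+\cdot))\Big|_{a=0}=-\sum_l\partial_l\Psi\;(\psi_l',\omega),$$
$$\tau(F)=\mathbb E\,\mathsf TF(R),\qquad\mathcal Q(F)=\tfrac12\,\mathbb E\int DF(R)(y)^2dy .$$
For any functional $F$, put $F^{[r]}(\zeta)=rF(\zeta^{(r)})$.

**Proposition 7.** For every $\kappa'\in(0,\kappa)$ there are $M\ge2$ and a cylinder function $F$ with $\tau(F)>0$ and the following property. For finite sets $\mathcal R$ of powers of $M$, as $\min\mathcal R\to\infty$,
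$$\tfrac14\,\mathbb E\Big|\nabla\sum_{r\in\mathcal R}F^{[r]}\Big|^2(\mathsf R)\le(1+o(1))\frac{4\tau(F)^2}{\kappa'\log M}\,|\mathcal R| .$$

### 4.1 Near-optimizers with bounded gradients

Let $\phi(y)=\min(y,y^{-2})$ and $\phi_k(y)=2^{-k/2}\phi(2^{-k}y)$. Direct summation gives the first estimate below, and (8) gives the second:
$$\sum_x\phi_k(x)\phi_l(x)\le C2^{-|k-l|/2},\tag{14}$$
$$|\langle d_l,f\rangle|\le C2^{-|k-l|}\quad\text{if }\|\nabla_xf\|_\infty\le\phi_k(x)\text{ for all }x.\tag{15}$$

**Lemma 8.** For every $\delta>0$ there is $A\ge1$ with the following property. For each even $n\ge4$ there are functions $v_k$ on Dyck paths of length $n$, indexed by $2\le2^k<n$, such that
$$\|\nabla_xv_k\|_\infty\le A\phi_k(x),\qquad\mathcal J_n\Big(\sum_kv_k\Big)\ge K_n-\delta\log n .$$

*Proof.* Let $b,T\ge1$, and define
$$\tilde d_k=(1-E_{k+1})\,c_{2^k}\min\{(\zeta_{2^k}+1)^2,\,b^22^k\},\qquad v_k=\int_0^{T4^k}Q_t\tilde d_k\,dt .$$
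By (5), $\|d_k-\tilde d_k\|_2\le Cb^{-1}2^{-k}$.

*Gradients.* The function to which $1-E_{k+1}$ is applied is $Cb2^{-3k/2}$-Lipschitz in $\zeta_{2^k}$. Let $t\to\infty$ in (3), with boundary values $0$ and $2$. This shows that raising the right endpoint by $2$ raises each height by at most $2$ on average, in a monotone coupling. So the conditional expectation has the same Lipschitz constant in $\zeta_{2^{k+1}\wedge n}$. Therefore
$$\|\nabla_y\tilde d_k\|_\infty\le Cb2^{-3k/2}\,\mathbf 1\{y\in\{2^k,2^{k+1}\}\}.$$

The formula $p_t(x,y)=\frac2\pi\int_0^\pi\sin(x\theta)\sin(y\theta)e^{-t(1-\cos\theta)}d\theta$ gives $p_t(x,y)\le Cxy\,t^{-3/2}$. Also $\int_0^\infty p_t(x,y)dt=2\min(x,y)$. For $x>y$, the Markov property and Doob's inequality then give $\int_0^tp_s(x,y)ds\le2yt/(x-y)^2$. By Lemma 3(b),
$$\|\nabla_xv_k\|_\infty\le CbT\phi_k(x),\qquad\|\nabla_xQ_t\tilde d_k\|_\infty\le Cb2^{-k/2}x\,t^{-3/2}.$$
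Inserting the second bound in (8) gives
$$\|Q_{t/2}\tilde d_k\|_2^2=\langle\tilde d_k,Q_t\tilde d_k\rangle\le Cb\,2^kt^{-3/2}.\tag{16}$$

*Near-optimality.* Put $u=(-\mathcal A)^{-1}h$, $\tilde u=(-\mathcal A)^{-1}\sum\tilde d_k$ and $v=\sum v_k$. Then $K_n-\mathcal J_n(v)=\mathcal D(u-v)$. By (9), $\mathcal D(u-\tilde u)\le Cb^{-2}\log n$. Next,
$$\tilde u-v=\int_T^\infty Q_{t/2}e_t\,dt,\qquad e_t=\sum_{k:\,T4^k<t}Q_{t/2}\tilde d_k .$$
Summing the square roots of (16) gives $\|e_t\|_2^2\le Cb\min(\sqrt{t/T},n)\,t^{-3/2}$.

For $\gamma>0$, Cauchy–Schwarz gives $\gamma(\int_0^\infty e^{-\gamma t/2}a_tdt)^2\le\int_0^\infty a_t^2dt$. Applying this in an eigenbasis of $\mathcal A$ yields
$$\mathcal D(\tilde u-v)\le\int_T^\infty\|e_t\|_2^2\,dt\le CbT^{-1/2}\log n .$$
Choose $b$ large, and then $T$ large. ∎

### 4.2 Limits for cylinder functions

Fix a cylinder function $F$. At a corner $x$, Taylor's formula gives, uniformly in the path,
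$$\nabla_xF^{[r]}(\zeta)=\pm2r^{-1/2}\big[DF(\zeta^{(r)})(x/r)+O(1/r)\big].\tag{17}$$
For large $r$, this gradient vanishes unless $cr\le x\le Cr$.

We claim that, as $r\to\infty$ and $r/n\to0$,
$$\tfrac14\mathbb E|\nabla F^{[r]}|^2(\mathsf R)\to\mathcal Q(F),\qquad\mathcal D(F^{[r]})\to\mathcal Q(F),\qquad\langle h,F^{[r]}\rangle\to2\tau(F).\tag{18}$$

Given $\mathsf R_0,\dots,\mathsf R_x$, the site $x$ is a corner with probability $\frac12+O(1/(1+\mathsf R_x))$. By the martingale law of large numbers, the density of corners in any interval $[ar,br]$ with $0<a<b$ tends to $1/2$ in probability. The density of sites with $\mathsf R_x\le1$ tends to zero. Since $DF(\omega)(y)$ is bounded and Lipschitz in $y$, uniformly in $\omega$, (17) gives the first limit. Together with (4), this also gives the second.

For the third limit, note that $\nu_{n-2}$ is $\nu_n$ conditioned on $\zeta_{n-2}=0$. By reversal, the laws of the first $n/2$ steps under $\nu_n$ and $\nu_{n-2}$ differ in total variation by at most $\|h_{n/2}\|_2\le C/n$. Also, $\nu_n^0$ is $\nu_{n-2}$ delayed by two steps. So
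$$\langle h,F^{[r]}\rangle=r\,\nu_{n-2}\big[F(\zeta^{(r)})-F(\zeta^{(r)}(\cdot-2/r))\big]+O(r/n).$$
This tends to $2\tau(F)$ by Taylor's formula, (4) and (5).

### 4.3 Smoothing

Fix $A$ and an integer $m\ge1$. Let $\Phi=A\sum_{k=0}^{m-1}\phi_k$ and $\mathsf X=L^1((0,\infty),\Phi\,dy)$.

**Lemma 9.** Consider a sequence of $n$ and $r=r(n)$ with $r\to\infty$ and $r/n\to0$. Suppose that
$$\|\nabla_xV_n\|_\infty\le r^{-1/2}\Phi(x/r),\qquad\liminf\mathcal J_n(V_n)\ge J_0 .$$
Then there is a cylinder function $F$ that is $24$-Lipschitz on $\mathsf X$ and satisfies $4\tau(F)-\mathcal Q(F)\ge J_0-1$.

*Proof.* *Compactness.* We have $\Phi(y')\ge\Phi(y)/4$ when $y'/y\in[\frac12,2]$. An affine function $u$ satisfies $\int_0^1|u|\ge|u(0)|/4$. Joining two paths through their maximum therefore gives
$$|V_n(\zeta)-V_n(\zeta')|\le8r\|\zeta^{(r)}-\zeta'^{(r)}\|_{\mathsf X}.$$
By McShane's extension theorem, $V_n=U_n^{[r]}$ for some $8$-Lipschitz $U_n:\mathsf X\to\mathbb R$. Adding constants, we may assume $U_n(0)=0$. Since $\mathsf X$ is separable, a subsequence of $U_n$ converges pointwise to an $8$-Lipschitz function $U$. We pass to this subsequence.

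*Approximation.* Partition $[1/i,i]$ into short intervals $I_l$. Choose smooth $\psi_l$ of integral one with $0\le\psi_l\le2\cdot\mathbf 1_{I_l}/|I_l|$. Put $\Pi_i\omega=\sum_l(\psi_l,\omega)\mathbf 1_{I_l}$. For fine enough partitions, $\|\Pi_i\|\le3$ and $\Pi_i\omega\to\omega$ for every $\omega\in\mathsf X$.

Truncate $U\circ\Pi_i$ at $\pm i$, and mollify it slightly in its finitely many coordinates. This gives $24$-Lipschitz cylinder functions $F_i$ that converge pointwise to $U$.

Since $|DF_i|\le24\Phi$, the gradients $DF_i(R)$ are bounded in $L^2(\mathbb P\otimes dy)$. By Mazur's lemma, we may replace $F_i$ by convex combinations of later terms so that these gradients converge strongly.

*The remainder.* Put $W=W_{n,i}=U_n-F_i$. Call a quantity *negligible* if its absolute value tends to zero under $\lim_i\limsup_n$.

The functions $W$ are uniformly Lipschitz, so their suprema on any compact set are negligible. Consider the laws of $\zeta^{(r)}$ under $\nu_n$ and under all the measures $\nu_n(\cdot\mid\zeta_x=0)$. By (5), Kolmogorov's criterion and $\int\sqrt y\,\Phi(y)\,dy<\infty$, these laws are tight in $\mathsf X$, and the norm has uniformly bounded moments under them. Hence
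$$\|W(\zeta^{(r)})\|_{L^2(\nu_n)}\quad\text{and}\quad\max_{x\text{ even}}\nu_n\big(|W(\zeta^{(r)})|\bigm|\zeta_x=0\big)\quad\text{are negligible.}\tag{19}$$

We deduce two facts from (19).

First, $\langle h,W^{[r]}\rangle=\sum_l\langle d_l,W^{[r]}\rangle$ is negligible. By (15), the $l$-th term is at most $C_{A,m}\min(2^l/r,\,r/2^l)$ in absolute value. This controls the terms with $2^l/r$ very large or very small. Each of the remaining terms is at most $C(r/2^l)\|W(\zeta^{(r)})\|_2$, which is negligible.

Second, $\mathcal D(W^{[r]},F^{[r]})=-\nu_n[W(\zeta^{(r)})\,r\mathcal AF^{[r]}]$ is negligible for each fixed cylinder function $F$. A flip changes each coordinate $(\psi_l,\zeta^{(r)})$ of $F$ by $O(r^{-3/2})$, and only $O(r)$ sites matter. Taylor's formula, (2) and summation by parts therefore give
$$|r\mathcal AF^{[r]}|\le C_F\Big(1+r^{-3/2}\sum_{x\le Cr}\zeta_x+r^{1/2}\sum_{cr\le x\le Cr}\mathbf 1\{\zeta_x=0\}\Big).$$
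The middle term is bounded in $L^2$. In the last sum, $\nu_n(\zeta_x=0)\le Cr^{-3/2}$. So (19) applies.

*Conclusion.* Since $V_n=F_i^{[r]}+W^{[r]}$,
$$\mathcal D(V_n)\ge2\mathcal D(F_i^{[r]},F_j^{[r]})+2\mathcal D(W^{[r]},F_j^{[r]})-\mathcal D(F_j^{[r]}).$$
Let $n$, then $i$, then $j$ tend to infinity. By (18), polarization and the strong convergence of the gradients, $\liminf\mathcal D(V_n)\ge\lim_j\mathcal Q(F_j)$. The first fact and (18) give $\limsup\langle h,V_n\rangle\le2\liminf_i\tau(F_i)$. Take $F=F_i$ with $i$ large. ∎

### 4.4 Proof of Proposition 7

Take $\delta=(\kappa-\kappa')/2$, and take $A$ and $v_k$ from Lemma 8. Let $M=2^m$, with $m$ to be chosen. In this proof the constants $C$ are absolute.

Split the indices $k$ into groups $jm\le k<(j+1)m$, and let $V_{n,j}$ be the sum of the $v_k$ in group $j$. There are $(1+o(1))\log n/\log M$ groups. By (14), the cross terms $\mathcal D(V_{n,i},V_{n,j})$ with $i\ne j$ have total absolute value at most $CA^2$ times the number of groups. By (15), $\mathcal J_n(V_{n,j})\le CAm$.

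Let $n\to\infty$ along a sequence with $K_n/\log n\to\kappa$. Discard the first and last $\lceil\sqrt{\log n}\rceil$ groups, which contribute at most $o(\log n)$. Some remaining group then satisfies
$$\mathcal J_n(V_{n,j})\ge(\kappa-\delta)\log M-CA^2-o(1).$$
Lemma 9, with $r=M^j$, gives a cylinder function $F$ with
$$4\tau(F)-\mathcal Q(F)\ge(\kappa-\delta)\log M-CA^2 .$$

The Lipschitz bound on $F$ gives $|\nabla_xF^{[M^j]}|\le CA\sum_{jm\le k<(j+1)m}\phi_k(x)$ for $j\ge1$. By (14) and (18), the left side in Proposition 7 is at most $(Q^*+o(1))|\mathcal R|$, where $Q^*=\mathcal Q(F)+CA^2$.

Since $A$ does not depend on $m$, we can choose $m$ so large that $4\tau(F)-Q^*\ge\kappa'\log M$. Then $\tau(F)>0$, and
$$4\tau(F)^2/Q^*\ge4\tau(F)-Q^*\ge\kappa'\log M .\qquad∎$$

## 5. The upper bound on the gap

Fix $\kappa'$, $M$ and $F$ as in Proposition 7, and fix $\varepsilon\in(0,1/4)$. Fix a smooth nondecreasing function $G$ equal to $-1$ on $(-\infty,3\alpha]$ and to $1$ on $[1-3\alpha,\infty)$, where $\alpha>0$. Constants may depend on these choices.

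### 5.1 A corrected crossing position

Let $X$ be the total length of the positive excursions. It is a function of the skeleton. It changes only when an excursion of length $2$ changes sign, so $|\nabla X|\le2\sqrt{\mathcal N}$. Such flips preserve $|\eta|$. Every other flip is a corner flip of $|\eta|$.

Let $\mathcal R_1$ and $\mathcal R_2$ be the sets of powers of $M$ in $[N^\varepsilon,N^{2\varepsilon}]$ and $[N^{3\varepsilon},N^{1-\varepsilon}]$ respectively. For real $a$ and $y>0$, put $\omega^\pm_{a,r}(y)=r^{-1/2}|\eta|(a\pm ry)$. For $i=1,2$, define
$$\Theta_i(a,\eta)=a-\frac1{\Lambda_i}\sum_{r\in\mathcal R_i}r\big[F(\omega^+_{a,r})-F(\omega^-_{a,r})\big],\qquad\Lambda_i=2\sum_{r\in\mathcal R_i}\mathbb E\,\mathsf TF(\mathsf R^{(r)}).$$
Then $\Lambda_i\sim2\tau(F)|\mathcal R_i|$, which is of order $\log N$, and
$$\partial_a\Theta_i=-\frac1{\Lambda_i}\sum_\pm\sum_{r\in\mathcal R_i}\big[\mathsf TF(\omega^\pm_{a,r})-\mathbb E\,\mathsf TF(\mathsf R^{(r)})\big].\tag{20}$$

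Set
$$Y_1=\Theta_1(X,\eta),\qquad Y=\Theta_2(Y_1,\eta).$$
The first correction makes the fluctuations of $\partial_a\Theta_2$ irrelevant to the leading constant. Since $F$ is bounded, $|Y_1-X|=o(N^{2\varepsilon})$ and $|Y-X|=o(N^{1-\varepsilon})$, uniformly in $\eta$.

Put
$$\xi_i=\sup_a|\partial_a\Theta_i(a,\eta)|,\qquad\chi_i^2=\sum_x\sup_a|\Theta_i(a,\eta^x)-\Theta_i(a,\eta)|^2 .$$
The suprema are over $|a-X|\le2$ for $i=1$, and over $|a-X|\le N^{2\varepsilon}$ for $i=2$. Changing one argument at a time gives
$$|\nabla Y|\le\chi_2+\xi_2\big(\chi_1+2\xi_1\sqrt{\mathcal N}\big).\tag{21}$$

Call a skeleton *central* if $2\alpha\le X/N\le1-2\alpha$. Call a central skeleton *good* if it equals $\sigma(\mathbf d,a)$ for some $\mathbf d$ with $|\mathbf d|\le N^{\varepsilon/2}$. Its *orientation* is the sign $\mathsf s$ in $\mathbf d$.

**Lemma 10.** For every skeleton, $\mu_\sigma(|\nabla Y|^2)\le C\mathcal N$. Uniformly over good skeletons of orientation $+$,
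$$\tfrac14\mu_\sigma(|\nabla Y|^2)\le\frac{2+o(1)\,\mathcal N}{\kappa'(1-4\varepsilon)\log N}.\tag{22}$$

*Proof.* By (17), scale $r$ contributes at most $C\Lambda_i^{-1}r^{-1/2}\mathbf 1\{cr\le|x-X|\le Cr\}$ to the increment at $x$ in $\chi_i$. Each $x$ meets a bounded number of scales. So $\chi_i^2\le C/\log N$ for every path.

Let
$$H_r=1+r^{-3/2}\int_{|x-X|\le Cr}\big||\eta|(x)-|\eta|(X)\big|\,dx .$$
By (5), every moment of $H_r$ under $\mu_\sigma$ is bounded uniformly in $r$ and $\sigma$. The functions $\psi_l'$ and $\psi_l''$ have integral zero. So for $|a-X|\le r$,
$$|(\psi_l',\omega^\pm_{a,r})|+|(\psi_l'',\omega^\pm_{a,r})|\le CH_r .\tag{23}$$
Thus $\|\xi_i\|_{L^4(\mu_\sigma)}\le C$, and (21) proves the first assertion.

Now let $\sigma$ be good with orientation $+$. Its two long excursions have length at least $\alpha N$. Their facing ends lie within $O(N^{\varepsilon/2})$ of $X$. Let $\zeta^-$ and $\zeta^+$ be the Dyck paths of the left and right long excursions, read outwards from these ends.

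In the relevant ranges of $a$ and $r$, passing from $\omega^\pm_{a,r}$ to $(\zeta^\pm)^{(r)}$ involves horizontal and vertical shifts of size $O(N^{-\varepsilon/2})$. By (23), the pairings with $\psi_l$ and $\psi'_l$ change by $O(N^{-\varepsilon/2}H_r)$. Put $\Xi_i(\zeta)=\sum_{r\in\mathcal R_i}\mathsf TF(\zeta^{(r)})$. Then (20) and (17) give
$$\xi_i\le\Lambda_i^{-1}\sum_\pm|\Xi_i(\zeta^\pm)-\mathbb E\,\Xi_i(\mathsf R)|+\mathrm{err},$$
$$\chi_2\le\Lambda_2^{-1}\Big(\sum_\pm\Big|\nabla\sum_{r\in\mathcal R_2}F^{[r]}\Big|^2(\zeta^\pm)\Big)^{1/2}+\mathrm{err},$$
where $\|\mathrm{err}\|_{L^4(\mu_\sigma)}\le CN^{-\varepsilon/2}$.

The main terms involve only the first $CN^{1-\varepsilon}$ steps of $\zeta^\pm$. By (4), we may bound their moments by replacing $\zeta^\pm$ with $\mathsf R$, at the cost of a factor $1+o(1)$. Proposition 7 gives
$$\tfrac14\mu_\sigma(\chi_2^2)\le\frac{2+o(1)}{\kappa'|\mathcal R_2|\log M}=\frac{2+o(1)}{\kappa'(1-4\varepsilon)\log N}.$$

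In Pitman's representation, resampling the $s$-th step of $\mathsf W$ changes $\mathsf R$ by at most $6$ everywhere. It affects only scales $r\ge cs$. So it changes $\Xi_i(\mathsf R)$ by at most $C\sum_{r\in\mathcal R_i,\,r\ge cs}r^{-1/2}\le Cs^{-1/2}$ in $L^4$. Burkholder's inequality for the Doob martingale gives
$$\|\Xi_i(\mathsf R)-\mathbb E\,\Xi_i(\mathsf R)\|_4^2\le C\sum_{s\le N}s^{-1}\le C\log N .$$
Hence $\|\xi_i\|_{L^4(\mu_\sigma)}\le C(\log N)^{-1/2}$. The second term of (21) therefore has $L^2$ norm at most $C\sqrt{\mathcal N}/\log N$. This proves (22). ∎

### 5.2 Proof of the upper bound in (11)

Let $\check\eta_x=\eta_{N-x}$. Let $\theta$ be the fraction of the first $\lfloor\alpha N\rfloor$ steps that lie in positive excursions. Define
$$\hat Y=\theta\,Y(\eta)+(1-\theta)Y(\check\eta),\qquad f=G(\hat Y/N).$$
Since $X(\check\eta)=X(\eta)$, we have $|\hat Y-X|\le N^{1-\varepsilon}$ for large $N$. Since $|\nabla\theta|\le C\sqrt{\mathcal N}/N$,
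$$|\nabla\hat Y|\le\theta|\nabla Y|(\eta)+(1-\theta)|\nabla Y|(\check\eta)+CN^{-\varepsilon}\sqrt{\mathcal N}.$$
On a good skeleton, $\theta$ is within $CN^{\varepsilon/2-1}$ of $1$ or of $0$, according as the orientation is $+$ or $-$. Reversal exchanges the orientations. So $\hat Y$ satisfies the bounds of Lemma 10, with (22) valid for both orientations. Moreover,
$$|\nabla f|\le N^{-1}\big(G'(X/N)+o(1)\big)\,|\nabla\hat Y|\;\mathbf 1\{\sigma\text{ central}\}.$$

Consider a central skeleton with $k$ excursions that is not good. It has a positive and a negative excursion, each of length at least $2\alpha N/k$. It also has a third excursion of length at least $N^{\varepsilon/2}/k$. Choose the three indices, and sum over all lengths except one of the two long ones, which is then determined. The total weight of these skeletons is at most
$$C\lambda^kk^3\cdot N(k/N)^3\cdot k^{1/2}N^{-\varepsilon/4}.$$
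Dividing by $Z_N$ and summing over $k$ gives $\mu(\mathcal N;\text{ central, not good})\le CN^{-1/2-\varepsilon/4}$. These skeletons contribute $O(N^{-5/2-\varepsilon/4})$ to $\mu(|\nabla f|^2)$.

For good skeletons, use (10) and (22), and sum over decorations and even $a$. The number of excursions has finite mean under $p$. By (1),
$$\mathcal E(f)\le\frac{\beta+o(1)}{\kappa'(1-4\varepsilon)N^{5/2}\log N}\int_0^1\frac{G'(s)^2}{(s(1-s))^{3/2}}\,ds .$$

The same estimates give $\mu(\text{central})=O(N^{-1/2})$. Off this event, $f$ is the sign of $X-N/2$. By symmetry, $\operatorname{Var}_\mu f\to1$.

The infimum of the integral over $G$ and $\alpha$ is $4/I$. It is approached by approximating $G'(s)=2(s(1-s))^{3/2}/I$. Letting $\varepsilon\downarrow0$ and $\kappa'\uparrow\kappa$ completes the proof of (11). ∎

## 6. Mixing from an arbitrary initial path

We show that the relative entropy drops to $O(N^{2/5})$ in time $o(T_{\rm rel})$. After that, (12) removes every nonconstant mode except $g$.

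**Lemma 11.** If $\mu(f^2)=1$ and $\mu(f^2\max_x\eta_x^2)\le C_0N$, then
$$\operatorname{Ent}_\mu(f^2)\le CN^{2/5}+CN^{12/5}(\log N)^2\,\mathcal E(f),$$
where $C$ depends only on $C_0$ and $\lambda$.

*Proof.* Put $\ell=\lceil N^{4/5}\rceil$.

*The number of excursions.* Let $n\le\ell$ be even, let $\varphi$ be a function on paths of length $n$, and put $\bar\varphi=\mu_n(\varphi\mid S)$. By symmetry, $\mathcal N$ is independent of $S$. Writing $\mathcal E_n$ for the Dirichlet form of $\mu_n$, Proposition 6 gives
$$\mu_n(\mathcal N\varphi^2)\le2\mu_n(\mathcal N)\mu_n(\bar\varphi^2)+2\ell\,\mu_n((\varphi-\bar\varphi)^2)\le C\mu_n(\varphi^2)+C\ell^3\log N\;\mathcal E_n(\varphi).$$

Split $\{0,\dots,N\}$ into $O(N/\ell)$ blocks of at most $\ell$ sites. In a block containing at least two zeros, condition on its first and last zeros and on the path outside them. The path between them has law $\mu_n$ for some $n\le\ell$. Apply the last inequality, average, and sum over blocks:
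$$\mu(\mathcal Nf^2)\le CN/\ell+C\ell^3\log N\;\mathcal E(f).\tag{24}$$

*Coarse-graining.* Given $\sigma$, cut every Dyck path longer than $2\ell$ into pieces with lengths in $[\ell,2\ell]$, at points depending only on $\sigma$. Treat each shorter Dyck path as one piece. Let $\mathcal C$ record $\sigma$ and the heights at the cuts.

Given $\mathcal C$, the pieces are independent, and each is the equilibrium of a wall chain with at most $4^\ell$ states. A measure with smallest atom $\nu_*$ satisfies $\operatorname{Ent}(\varphi^2)\le(2+\log(1/\nu_*))\operatorname{Var}\varphi$, by [8, Corollary A.4]. Tensorization of entropy and Lemma 3(a) therefore give
$$\mu[\operatorname{Ent}(f^2\mid\mathcal C)]\le C\ell^3\mathcal E(f).$$

Consider two nonnegative heights that differ by $y$ and can be joined in $s$ steps. The number of nonnegative paths joining them is at least $B(s,y)\ge2^s(s+1)^{-2}e^{-y^2/s}$. Also $-\log\mu(\sigma)\le C\mathcal N\log N$. So the probability $\mu(\mathcal C)$ of the observed value of $\mathcal C$ satisfies
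$$-\log\mu(\mathcal C)\le C\mathcal N\log N+C\frac N\ell\Big(\log N+\frac{\max_x\eta_x^2}\ell\Big).$$
By the chain rule for entropy,
$$\operatorname{Ent}_\mu(f^2)\le-\mu[f^2\log\mu(\mathcal C)]+\mu[\operatorname{Ent}(f^2\mid\mathcal C)].$$
Insert (24) and the hypothesis on the heights. ∎

**Proof of Theorem 2.** All estimates below are uniform in the initial path $\eta$. Let $f_t$ be the density of $P_t(\eta,\cdot)$ with respect to $\mu$.

*Heights.* Under the monotone coupling, the polymer stays below the chain that starts from the maximal path and is restricted to be positive on $(0,N)$. This restricted chain is a wall chain raised by one. By (3), it differs from a stationary copy at time $t$ with probability at most $CN^2e^{-ct/N^2}$. The same argument applies from below. By (5),
$$\mu(f_t\max_x\eta_x^2)\le CN\qquad\text{for }t\ge t_0:=N^2(\log N)^2 .$$

*Entropy.* Let $H(t)=\operatorname{Ent}_\mu(f_t)$, which is always at most $CN$. The standard inequality $H'(t)\le-4\mathcal E(\sqrt{f_t})$ and Lemma 11 give, for $t\ge t_0$,
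$$H'(t)\le-\frac{H(t)-CN^{2/5}}{CN^{12/5}(\log N)^2}.$$
Hence $H(t_1)\le CN^{2/5}$ at time $t_1=N^{12/5}(\log N)^4$.

Let $\tilde f=f_{t_1}\mathbf 1\{\log f_{t_1}\le N^{2/5}\log N\}$. Then
$$\|f_{t_1}-\tilde f\|_1\le\frac{H(t_1)+1}{N^{2/5}\log N}\to0,\qquad\|\tilde f\|_2\le e^{N^{2/5}\log N}.$$

*Spectral decomposition.* By (12), $e^{-\gamma_2t_1}\|\tilde f\|_2\to0$. Put $b=\mu(\tilde fg)$. Uniformly in $t\ge2t_1$,
$$\|f_t-1-b\,e^{-\gamma_1(t-t_1)}g\|_{L^1(\mu)}\to0 .$$
By (11), $\gamma_1t_1\to0$. Testing against $S$ at time $2t_1$ and using (13) gives $|b|\le1+o(1)$. Let $b_\eta$ be the point of $[-1,1]$ nearest to $b$. By (13) again,
$$\sup_{t\ge2t_1}\|f_t-1-b_\eta e^{-\gamma_1t}S\|_{L^1(\mu)}\to0 .$$
Since $2t_1\le L^{12/5}(\log L)^5$ for large $L$, this is the first assertion.

It follows that $\max_\eta\|P_t(\eta,\cdot)-\mu\|_{TV}\le\frac12e^{-\gamma_1t}+o(1)$ for $t\ge2t_1$. Conversely, evaluating $P_tg=e^{-\gamma_1t}g$ at a maximizer of $|g|$ shows that this distance is at least $\frac12e^{-\gamma_1t}$ for every $t$. Therefore $T_{\rm mix}(\delta)\sim T_{\rm rel}\log\frac1{2\delta}$. ∎

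Taking $\delta=1/(2e)$ and using (11) with $N=2L$ proves Theorem 1.
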